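\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{parskip}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\MS}{\mathrm{SS}}
\newcommand{\MSi}{\mathrm{SS}^{\infty}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\W}{\mathsf{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\title{Reeb chords of hypertight Legendrians in cosphere bundles}
\author{Claude}
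\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A closed Legendrian in a cosphere bundle is called hypertight if some supporting contact form has no homotopically trivial Reeb chords on it. We use such a form to attach a sheaf to the Legendrian, and then use the sheaf to find non-trivial chords for every contact form. This proves Arnold's chord conjecture for all Legendrian spheres over nonpositively curved manifolds, for all Legendrian tori over negatively curved manifolds, and for all Legendrians over hyperbolic three-manifolds whose fundamental group has image of infinite index.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Lambda$ be a closed Legendrian submanifold of a closed contact manifold and let $\alpha$ be a supporting contact form. A \textbf{Reeb chord} is a non-constant Reeb trajectory of $\alpha$ with both ends on $\Lambda$. Arnold's chord conjecture \cite{Ar} predicts that there always is one.

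Mohnke \cite{Mo} proved the conjecture for boundaries of subcritical Stein manifolds, and Hutchings and Taubes \cite{HT} proved it in dimension three. Shelukhin \cite{Sh} recently added Brieskorn manifolds and many prequantisation spaces. For the cosphere bundle $S^*Q$ of a closed manifold $Q$, Bro\'ci\'c, Cant and Shelukhin \cite{BCS} treated conormal bundles. Guo and Zhou \cite{GZ} treated all Legendrians over $T^3$, $S^1\times S^2$ and some other bases, see also \cite{BC}. To our knowledge, none of these results applies to a general Legendrian sphere or torus over a hyperbolic manifold of dimension at least three.

In this paper we settle these cases. The statement of our main theorem is modelled on results of Meiwes and Naef \cite{MN}, who extended work of Albers, Fuchs and Merry \cite{AFM}. They place one contact form without contractible Reeb orbits at the concave end of the symplectisation. This yields an invariant which can be evaluated on every other contact form, and which forces non-contractible orbits in the presence of a positive loop. We prove an analogous statement for chords, with sheaves in place of Rabinowitz Floer homology. The role of the positive loop is played by a deck transformation.

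Let $Q$ be closed and connected of dimension $n\geq2$, with universal cover $X$. Let $\Lambda\subset S^*Q$ be a closed connected Legendrian, and let $\Gamma\subset\pi_1(Q)$ be a subgroup containing the image of $\pi_1(\Lambda)$. Put $Y:=X/\Gamma$. Then $\Lambda$ has a lift $\hat\Lambda\subset S^*Y$ which projects diffeomorphically to $\Lambda$, and we denote by $\tilde\Lambda\subset S^*X$ the preimage of $\hat\Lambda$. Every chord lifts to a trajectory from $\tilde\Lambda$ to $g\tilde\Lambda$ for some $g\in\pi_1(Q)$. The double coset $\Gamma g\Gamma$ is the \textbf{class} of the chord, and it is \textbf{trivial} if $g\in\Gamma$. We call $\Lambda$ \textbf{hypertight} (with respect to $\Gamma$) if some supporting contact form $\alpha_0$ has no chord of trivial class. No condition is imposed on closed orbits.

\begin{defn}\label{def:adm}
The subgroup $\Gamma$ is \textbf{admissible} in each of the following cases.
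\begin{enumerate}
\item[(A)] There is a fibre bundle $N\to Q\to B$ with $N$ closed, connected and aspherical, the universal cover of $B$ is diffeomorphic to $\R^d$ with $d\geq1$, and $\Gamma=\pi_1(N)$. The fibre may be a point, in which case $X\cong\R^n$ and $\Gamma$ is trivial.
\item[(B)] $Q$ has a metric of negative sectional curvature, and $\Gamma$ is quasi-convex and of infinite index.
\end{enumerate}
\end{defn}

Our main technical result reads as follows.

\begin{thm}\label{main}
Let $\Gamma$ be admissible and let $\Lambda$ be hypertight. Then there is an infinite set of non-trivial classes such that every supporting contact form has a chord in each of them. In case (A) with $d\geq2$, this set contains all but finitely many classes.
\end{thm}

A counterexample to the chord conjecture would be hypertight. This gives the main application.

\begin{thm}\label{chord}
Assume that the image of $\pi_1(\Lambda)$ in $\pi_1(Q)$ lies in an admissible subgroup. Then $\Lambda$ has a Reeb chord for every supporting contact form. More precisely, every such form has a chord of trivial class or has chords in infinitely many classes.
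\end{thm}

\begin{cor}\label{cor}
A closed connected Legendrian $\Lambda\subset S^*Q$ has a Reeb chord for every supporting contact form in each of the following situations.
\begin{enumerate}
\item[i)] $X$ is diffeomorphic to $\R^n$ and $\pi_1(\Lambda)$ is finite. This includes all Legendrian spheres over nonpositively curved manifolds of dimension $n\geq3$.
\item[ii)] $Q$ is negatively curved and $\pi_1(\Lambda)$ has no non-abelian free subgroup. This includes all Legendrian tori.
\item[iii)] $Q$ is a hyperbolic three-manifold and the image of $\pi_1(\Lambda)$ has infinite index.
\item[iv)] $\pi_1(\Lambda)$ is generated by $k$ elements, and $Q$ has sectional curvature at most $-1$ and injectivity radius at least $r(k)$, for a constant $r(k)$ depending only on $k$.
\end{enumerate}
\end{cor}

\begin{rem}$ $
\begin{enumerate}
\item[i)] We assume nothing about the Legendrian isotopy class, the Maslov class or fillings of $\Lambda$, and the contact form may be degenerate.
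\item[ii)] We do not prove the conjecture for all Legendrians in these cosphere bundles. In particular, the argument says nothing when the image of $\pi_1(\Lambda)$ has finite index, since two lifts of $\Lambda$ can then not be separated by a wall.
\end{enumerate}
\end{rem}

\begin{ex}
By residual finiteness, every closed hyperbolic manifold has finite covers of arbitrarily large injectivity radius. So for any closed manifold $L$ there is such a cover in whose cosphere bundle the conjecture holds for all Legendrians diffeomorphic to $L$.
\end{ex}

Here is the plan. Guillermou's doubling construction \cite{Gu} gives a sheaf microsupported on $\hat\Lambda$ and a push-off of $\hat\Lambda$. The flow of $\alpha_0$ removes the push-off, in the way Guillermou quantises exact Lagrangians. We show that the resulting sheaf cannot have compact support. It therefore pairs non-trivially with a similar sheaf attached to a distant lift of $\Lambda$. On the other hand, any Reeb flow without chords between the two lifts makes this pairing vanish.

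\section{The wrapping functor}

From now on $\Gamma$ is admissible. In particular, $X$ is contractible and $Y$ is non-compact. We fix a Riemannian metric on $Q$, negatively curved in case (B), and lift it to all covers. We also fix a real analytic structure on $Q$. Our statements are invariant under contact isotopies, so by \cite[Chapter 6]{CE} we may assume that $\Lambda$ is real analytic.

A supporting contact form $\alpha$ corresponds to a positive function $h$ on $T^*Q\setminus0$ which is homogeneous of degree one. The Hamiltonian flow of $h$ induces the Reeb flow $\phi^s_\alpha$. We use the same letters on covers of $Q$, and write $-\Lambda$ for the image of $\Lambda$ under $\xi\mapsto-\xi$.

Our coefficients are the commutative dg algebra $\kk:=\F_2[u,u^{-1}]$ with $\deg u=1$ and zero differential. Every dg $\kk$-module is equivalent to a direct sum of copies of $\kk$, so a tensor product of non-zero modules is non-zero. A \textbf{sheaf} is an object of the stable $\infty$-category of sheaves of $\kk$-modules. Its stalks may have infinite rank. All functors are derived, and $F^\vee:=\sHom(F,\kk)$. For a sheaf $F$ on a manifold $Z$, we denote by $\MS(F)\subset T^*Z$ the microsupport and by $\MSi(F)\subset S^*Z$ the image of its non-zero part. We say that $F$ is \textbf{simple} along a Legendrian $L$ if $\MSi(F)$ agrees with $L$ near $L$ and the microstalks of $F$ along $L$ have rank one.

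Let $q:Z\times\R\to Z$ be the projection and let $(s,\sigma)$ be the coordinates on $T^*\R$. For a sheaf $\cF$ on $Z\times\R$ and an interval $I$, put $\cF_I:=\cF\otimes\kk_{Z\times I}$. The restriction to $Z\times\{s\}$ is denoted by $\cF_s$.

We will use the following facts. Their original statements concern bounded complexes; for the present generality see \cite{RS,NS,Ku}.

\begin{enumerate}
\item[(S1)] \cite[Chapter 5]{KS}. A sheaf with $\MSi(F)=\emptyset$ is locally constant. The microsupport of a direct sum lies in the closure of the union of the microsupports. If $f$ is proper and $\eta\in\MS(f_*F)$, then $f^*\eta\in\MS(F)$ at some point of the fibre. If $\MSi(F_1)\cap-\MSi(F_2)=\emptyset$, then $\MS(F_1\otimes F_2)\subset\MS(F_1)+\MS(F_2)$. If $F_1$ is constructible, then $\MS(F_1^\vee)=-\MS(F_1)$, and $\sHom(F_1,F_2)\cong F_1^\vee\otimes F_2$ provided $\MSi(F_1)\cap\MSi(F_2)=\emptyset$.

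\item[(S2)] Tamarkin's estimate \cite[Theorem 1.16]{GS}. If $\xi\in\MS(q_!\cF)$, then there is a sequence $(\xi_j,s_j,\sigma_j)\in\MS(\cF)$ with $\xi_j\to\xi$ and $\sigma_j\to0$.

\item[(S3)] \cite[Proposition 5.2.3]{KS}. If $\sigma\leq0$ on $\MS(\cF)$, then
\[
\RG(V\times(a,\infty),\cF)\to\RG(V\times(a,b),\cF)
\]
is an isomorphism for every open $V\subset Z$ and all $-\infty\leq a<b$. Consequently, $q_!\cF_{(-\infty,a]}=0$ and $q_!\cF\cong q_!\cF_{(a,\infty)}$ for all $a\in\R$.

\item[(S4)] \cite[Theorem 3.7, Proposition 3.12]{GKS}. Let $h_s$, $s\in\R$, be a smooth family of degree one homogeneous functions on $T^*Z\setminus0$ whose isotopy $\psi^s$ is globally defined. For every sheaf $F$ on $Z$ there is a unique sheaf $\Phi F$ on $Z\times\R$ with $(\Phi F)_0=F$ and
\[
\MS(\Phi F)\setminus0=\{(\psi^s\xi,\,s,\,-h_s(\psi^s\xi))\mid \xi\in\MS(F)\setminus0,\ s\in\R\}.
\]
By uniqueness, $\Phi$ commutes with pull-back to covers.

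\item[(S5)] Involutivity \cite[Theorem 6.5.4]{KS}. Let $L$ be a connected Legendrian. If $\MSi(F)$ is contained in $L$ near $L$, then it either contains $L$ or is disjoint from $L$.

\item[(S6)] Doubling \cite[Parts 10 and 11]{Gu}, \cite{NS,KL}. Let $L\subset S^*Z$ be a compact analytic Legendrian and let $L^+$ be a sufficiently small positive Reeb push-off. Then there is a sheaf $D$ with $\MSi(D)\subset L\cup L^+$ which is simple along $L$.
\end{enumerate}

\begin{rem}
The doubling construction turns any microsheaf on $L$ into a sheaf as in (S6). Over $\F_2$, the stack of microsheaves on $L$ is classified by the Maslov class, viewed as a map $L\to B\mathrm{Pic}(\F_2)\simeq S^1$. Since $\kk[1]\cong\kk$, this stack becomes trivial over $\kk$, and so it has a simple global section. This is the reason for our choice of coefficients.
\end{rem}

Now let $Z$ be a cover of $Q$, let $\alpha$ be a supporting contact form, and let $\Phi^\alpha$ be the functor of (S4) for $h_s=h$.

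\begin{defn}
The \textbf{wrapping} of a sheaf $F$ on $Z$ is $\W_\alpha F:=q_!(\Phi^\alpha F)[1]$.
\end{defn}

This is the colimit of the sheaves $\Phi^\alpha_sF:=(\Phi^\alpha F)_s$, as studied by Kuo \cite{Ku}. It commutes with pull-back to covers. On $\MS(\Phi^\alpha F)$ we have $\sigma=-h(\xi)$, so (S2) shows that $\W_\alpha F$ is \emph{locally constant}.

\section{Continuation maps}

By (S3), the triangle $\kk_{(s,\infty)}\to\kk_{[s,\infty)}\to\kk_{\{s\}}$ induces a \textbf{continuation map}
\[
\Phi^\alpha_sF\longrightarrow\W_\alpha F
\]
for each $s\in\R$. The next lemma shows that pairings do not notice this map unless there are chords.

\begin{lem}\label{cont}
Let $Z$ be a cover of $Q$, let $F,H$ be sheaves on $Z$ and let $a\in\R$. Assume one of the following.
\begin{enumerate}
\item[i)] $H$ is locally constant.
\item[ii)] $\MSi(F)\subset L_1$ and $\MSi(H)\subset-L_2$, where $L_1,L_2$ are unions of components of the preimage of $\Lambda$ in $S^*Z$, and $\phi_\alpha^s(L_1)\cap L_2=\emptyset$ for all $s>a$.
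\end{enumerate}
Then for all $s>a$ the continuation map induces an isomorphism
\[
\RG_c(Z,H\otimes\Phi^\alpha_sF)\cong\RG_c(Z,H\otimes\W_\alpha F).
\]
\end{lem}

\begin{proof}
Put $\cF:=q^*H\otimes\Phi^\alpha F$. We claim that over each compact interval $I\subset(a,\infty)$ there is a constant $C$ with
\begin{equation}\label{cone}
|\sigma|\leq C|\xi|\qquad\text{for all }(\xi,s,\sigma)\in\MS(\cF).
\end{equation}
We have $\sigma=0$ on $\MS(q^*H)$, while $\sigma<0$ on the non-zero part of $\MS(\Phi^\alpha F)$. So (S1) applies, and every point of $\MS(\cF)$ has the form $(\xi_1-\xi_2,s,-h(\xi_1))$ with $\xi_1\in\MS(\Phi^\alpha_sF)$ and $-\xi_2\in\MS(H)$. In case i) we have $\xi_2=0$, and \eqref{cone} follows from the compactness of $Q$.

In case ii) it suffices to bound the distance between $\phi^s_\alpha(L_1)$ and $L_2$ from below for $s\in I$, because then $|\xi_1-\xi_2|\geq c|\xi_1|$ for some $c>0$. Suppose that $x_j\in L_1$, $y_j\in L_2$ and $s_j\in I$ satisfy $\mathrm{dist}(\phi_\alpha^{s_j}x_j,y_j)\to0$. After passing to a subsequence, $s_j\to s$, and the projections of $x_j$ and $y_j$ converge to points $x,y\in\Lambda$ with $\phi^s_\alpha x=y$. Lifting short paths in $\Lambda$ gives lifts $x_j'\in L_1$ of $x$ and $y_j'\in L_2$ of $y$, close to $x_j$ and $y_j$. Then $\phi^s_\alpha x_j'$ and $y_j'$ are lifts of $y$ whose distance tends to zero. They coincide for large $j$, contrary to the assumption. This proves \eqref{cone}.

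Let $\cA$ be the direct image with proper supports of $\cF$ under $Z\times\R\to\R$. We factor this map through $Q\times\R$. The first factor is a covering, so it locally produces a direct sum and preserves the closed condition \eqref{cone}. The second factor is proper. Hence (S1) shows that $\cA$ is constant on $(a,\infty)$. The map in the statement is $\cA_s\to\RG_c((s,\infty),\cA)[1]$, and its fibre $\RG_c([s,\infty),\cA)$ vanishes.
\end{proof}

\subsection{Invariance}

For a sheaf $F$ on $Y$ we write $\tilde F$ for its pull-back to $X$.

\begin{defn}
A sheaf $F$ on $Y$ is \textbf{null} if $\RG_c(X,\tilde F)=0$.
\end{defn}

This notion involves no contact form. It is what lets us pass from one form to all others.

\begin{prop}\label{inv}
Let $\alpha$ be any supporting contact form.
\begin{enumerate}
\item[i)] If $F$ is null, then $\W_\alpha F=0$, and $\RG_c(Y,F\otimes E)=0$ for every locally constant sheaf $E$.
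\item[ii)] For every sheaf $G$ on $Y$, the fibre of $G\to\W_\alpha G$ is null.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{cont} i) with $H=\kk$, the map $\RG_c(X,\tilde G)\to\RG_c(X,\W_\alpha\tilde G)$ is an isomorphism for every $G$. This proves ii). Since $X$ is contractible, $\W_\alpha\tilde F$ is constant. If its stalk is $P$, then $P[-n]\cong\RG_c(X,\tilde F)$. So $\W_\alpha F=0$ when $F$ is null. The remaining assertion is Lemma \ref{cont} i) on $Y$ with $H=E$.
\end{proof}

\section{Definition of the sheaf of a hypertight Legendrian}

In this section $\Lambda$ is hypertight. Let $\alpha_0$ be a form without chords of trivial class, with Hamiltonian $h_0$ and flow $\phi_0^s$. On $S^*Y$ this means
\begin{equation}\label{hyp}
\phi_0^s(\hat\Lambda)\cap\hat\Lambda=\emptyset\qquad\text{for all }s>0.
\end{equation}

\begin{prop}\label{exist}
There is a null sheaf $F$ on $Y$ with $\MSi(F)=\hat\Lambda$ which is simple along $\hat\Lambda$.
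\end{prop}

\begin{proof}
Take $D$ as in (S6), with $\MSi(D)\subset\hat\Lambda\cup\Lambda^+$ and $\Lambda^+=\phi_0^\epsilon(\hat\Lambda)$. Choose a smooth function $\theta:\R\to[\epsilon,\infty)$ with $\theta=\epsilon$ on $(-\infty,0]$, with $\theta'>0$ on $(0,\infty)$, and with $\theta'=1$ on $[1,\infty)$. Put $\Lambda_s:=\phi_0^{\theta(s)}(\hat\Lambda)$.

By \eqref{hyp} there is a smooth function $\chi:S^*Y\times\R\to[0,1]$, with support proper over $\R$, which vanishes near $\hat\Lambda\times\R$ and equals $1$ near $\bigcup_s\Lambda_s\times\{s\}$. The isotopy generated by $\theta'(s)\chi(\cdot,s)h_0\geq0$ fixes $\hat\Lambda$ and carries $\Lambda^+$ to $\Lambda_s$. Let $\cD$ be the sheaf on $Y\times\R$ that (S4) associates with $D$ and this isotopy. Consider the Legendrians
\begin{align*}
\mathbf{L}_0&:=\{(\xi,s,0)\mid[\xi]\in\hat\Lambda\},\\
\mathbf{L}_1&:=\{(\xi,s,-\theta'(s)h_0(\xi))\mid[\xi]\in\Lambda_s\},\\
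\mathbf{L}_2&:=\{(\xi,s,0)\mid[\xi]\in\Lambda^+\}
\end{align*}
in $S^*(Y\times\R)$. Then $\MSi(\cD)\subset\mathbf{L}_0\cup\mathbf{L}_1$, and $\cD=q^*D$ over $s<0$. Define $G:=q_!\cD[1]$.

\emph{Claim 1: $\MSi(G)\subset\hat\Lambda$.} By (S3) we have $G\cong q_!\cD_{(1,\infty)}[1]$. Since $\sigma\leq0$ on $\MS(\kk_{(1,\infty)})$, it follows from (S1) that every point of $\MS(\cD_{(1,\infty)})$ with $\xi\neq0$ satisfies $[\xi]\in\hat\Lambda$ or $\sigma\leq-h_0(\xi)$. Now apply (S2).

\emph{Claim 2: $G$ is simple along $\hat\Lambda$.} By (S3), restriction to $s<0$ gives $q_*\cD\cong D$. The adjoint morphism $q^*D\to\cD$ is an isomorphism over $s<0$. Its cone $\cC$ satisfies $\MSi(\cC)\subset\mathbf{L}_0\cup\mathbf{L}_1\cup\mathbf{L}_2$. The Legendrian $\mathbf{L}_0$ is connected, and by \eqref{hyp} it is disjoint from the closed set $\mathbf{L}_1\cup\mathbf{L}_2$. As $\cC$ vanishes over $s<0$, (S5) gives $\MSi(\cC)\subset\mathbf{L}_1\cup\mathbf{L}_2$.

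Along a sequence in $\mathbf{L}_1$ with $\xi_j\to\xi\neq0$ and $\sigma_j\to0$ we have $\theta'(s_j)\to0$, hence $\theta(s_j)\to\epsilon$. Therefore (S2) gives $\MSi(q_!\cC)\subset\Lambda^+$. The triangle
\[
D=q_!q^*D[1]\longrightarrow G\longrightarrow q_!\cC[1]
\]
shows that $G$ and $D$ have the same microstalks along $\hat\Lambda$. This proves the claim.

Finally, let $F$ be the fibre of $G\to\W_{\alpha_0}G$. It is null by Proposition \ref{inv}. Since $\W_{\alpha_0}G$ is locally constant, Claims 1 and 2 hold for $F$ as well.
\end{proof}

\subsection{Non-compactness of the support}

The sheaf $F$ is locally constant away from the front of $\hat\Lambda$, which is compact. We have to know that it does not vanish at infinity. For this we need the following lemma, whose proof is given in Appendix \ref{app}.

\begin{lem}\label{finite}
Let $F$ be a sheaf on $Y$ with $\MSi(F)=\hat\Lambda$ which is simple along $\hat\Lambda$. If one stalk of $F$ vanishes, then $F$ is constructible.
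\end{lem}

\begin{prop}\label{escape}
The sheaf $F$ of Proposition \ref{exist} does not have compact support.
\end{prop}

\begin{proof}
Assume that it does. Since $Y$ is non-compact, $F$ is constructible by Lemma \ref{finite}. Put $\cF:=\Phi^{\alpha_0}F$. The sets $\MSi(q^*F)$ and $\MSi(\cF)$ are disjoint, because $\sigma=0$ on the first and $\sigma<0$ on the second. Hence $\sHom(q^*F,\cF)\cong q^*F^\vee\otimes\cF$ by (S1). The support of this sheaf is proper over $\R$. By \eqref{hyp}, Lemma \ref{cont} ii) and Proposition \ref{inv}, its direct image on $\R$ has stalk
\[
\RG_c(Y,F^\vee\otimes\cF_s)\cong\RG_c(Y,F^\vee\otimes\W_{\alpha_0}F)=0
\]
at every $s>0$. It follows that
\begin{equation}\label{vanish}
\Hom\big(F,q_*(\cF|_{s>0})\big)=\RG\big(Y\times(0,\infty),\sHom(q^*F,\cF)\big)=0.
\end{equation}

Next we identify $q_*(\cF|_{s>0})$. Let $j$ be the inclusion of $Y\times(0,\infty)$ into $Y\times\R$. By (S3), the sections of $\cF$ over $V\times(0,\delta)$ do not depend on $\delta\in(0,\infty]$, so $q_*(\cF|_{s>0})\cong(j_*j^*\cF)_0$. The covector $-ds$ does not belong to $\MS(\cF)$. By the definition of the microsupport, $\cF_0\to(j_*j^*\cF)_0$ is therefore an isomorphism. Thus $q_*(\cF|_{s>0})\cong F$, and \eqref{vanish} says that $\Hom(F,F)=0$. This is absurd, since $\MSi(F)\neq\emptyset$.
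\end{proof}

\begin{rem}\label{antipode}
The chords of $-\Lambda$ for the Hamiltonian $\xi\mapsto h_0(-\xi)$ are the reversed chords of $\Lambda$ for $h_0$. So $-\Lambda$ is hypertight as well, and we also obtain a null sheaf $H$ on $Y$ with $\MSi(H)=-\hat\Lambda$ and non-compact support.
\end{rem}

\section{Applications}

\subsection{The pairing across a wall}

For $g\in\pi_1(Q)$ and a sheaf $H$ on $Y$ we put $H_g:=g_*\tilde H$. Chords are detected as follows.

\begin{lem}\label{detect}
Let $F,H$ be sheaves on $Y$ with $\MSi(F)\subset\hat\Lambda$ and $\MSi(H)\subset-\hat\Lambda$, and assume that $F$ is null. If $g\notin\Gamma$ and
\[
\RG_c(X,H_g\otimes\tilde F)\neq0,
\]
then every supporting contact form has a chord in the class $\Gamma g\Gamma$.
\end{lem}

\begin{proof}
Suppose that $\alpha$ has no such chord. Then $\phi^s_\alpha(\tilde\Lambda)\cap g\tilde\Lambda=\emptyset$ for $s>0$. This also holds for $s=0$ because $g\notin\Gamma$, and for small negative $s$ because $\Lambda$ has no arbitrarily short chords. Lemma \ref{cont} ii), applied on $X$ at $s=0$, identifies $\RG_c(X,H_g\otimes\tilde F)$ with $\RG_c(X,H_g\otimes\W_\alpha\tilde F)$. The latter is zero by Proposition \ref{inv}.
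\end{proof}

The pairing can be computed once the two fronts are separated.

\begin{lem}\label{wall}
Let $X=U\cup V$ with $U,V$ open and contractible. Let $F',H'$ be sheaves on $X$ such that $F'|_U$ is locally constant with stalk $P$, and $H'|_V$ is locally constant with stalk $P'$. If $\RG_c(X,F')=\RG_c(X,H')=0$, then
\[
\RG_c(X,H'\otimes F')\cong P'\otimes P[1-n].
\]
\end{lem}

\begin{proof}
The sheaves $F'|_U$ and $H'|_V$ are constant. Put $S:=X\setminus V\subset U$. By Poincar\'e duality, $\RG_c(V,\kk)\to\RG_c(X,\kk)$ is an isomorphism, so $\RG_c(S,\kk)=0$. Hence $\RG_c(S,F')=0$, and therefore $\RG_c(V,F')=0$. It follows that $\RG_c(V,H'\otimes F')=P'\otimes\RG_c(V,F')=0$, and so
\[
\RG_c(X,H'\otimes F')\cong\RG_c(S,H'\otimes F')\cong\RG_c(S,H')\otimes P.
\]
Finally, $\RG_c(X,H')=0$ gives $\RG_c(S,H')\cong\RG_c(V,H')[1]\cong P'[1-n]$.
\end{proof}

\subsection{Existence of non-trivial chords}

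\begin{proof}[Proof of Theorem \ref{main}]
Let $F$ and $H$ be the null sheaves of Proposition \ref{exist} and Remark \ref{antipode}. Neither has compact support. Let $K\subset X$ be the front of $\tilde\Lambda$, which is also the front of $-\tilde\Lambda$. Both $\tilde F$ and $\tilde H$ are locally constant on $X\setminus K$. By Lemma \ref{detect}, it is enough to find infinitely many non-trivial classes $\Gamma g\Gamma$ with
\begin{equation}\label{goal}
\RG_c(X,H_g\otimes\tilde F)\neq0.
\end{equation}

\emph{Case (A) with $d\geq2$.} Here $Y\cong N\times\R^d$ and $X\cong\tilde N\times\R^d$, where $\tilde N$ is contractible. The classes are the elements of $\pi_1(B)$, which acts on $\R^d$. Choose a closed ball $O\subset\R^d$ containing the projection of $K$. The complement of $O$ is connected, so $F$ and $H$ are locally constant and non-zero on $N\times(\R^d\setminus O)$.

For all but finitely many classes we have $gO\cap O=\emptyset$. By the disc theorem, a diffeomorphism of $\R^d$ then takes $O$ and $gO$ to two round balls. Hence $\R^d$ is the union of two contractible open sets, the first disjoint from $O$ and the second disjoint from $gO$. Let $U$ and $V$ be their preimages in $X$. Lemma \ref{wall} gives \eqref{goal}.

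\emph{Case (A) with $d=1$.} Let $t\in\pi_1(Q)$ cover the translation of $\R$ by $1$, and choose $R$ with $K\subset\tilde N\times(-R,R)$. Each of $F$ and $H$ is non-zero on at least one end of $Y=N\times\R$. After possibly reversing $\R$, we may assume that $F$ is non-zero on the positive end and that one of the following holds.

a) $H$ is non-zero on the negative end. For $m>2R$ and $g=t^m$, apply Lemma \ref{wall} with $U=\tilde N\times(R,\infty)$ and $V=\tilde N\times(-\infty,m-R)$. This gives \eqref{goal}.

b) $F$ vanishes on the negative end. Then $F$ is constructible by Lemma \ref{finite}, and we replace $H$ by $F^\vee$, which also satisfies $\MSi(F^\vee)=-\hat\Lambda$. Let $E$ be the locally constant sheaf on $Y$ which agrees with $F$ on the positive end. Its stalk $P$ is non-zero and of finite rank. For $m>2R$ and $g=t^m$, the support of $H_g$ lies in $\tilde N\times(R,\infty)$, where $\tilde F$ is constant. So the left side of \eqref{goal} is $\RG_c(X,\tilde H)\otimes P$, and it remains to show that $F^\vee$ is not null.

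Suppose that it is. Then $\RG_c(Y,F^\vee\otimes E)=0$ by Proposition \ref{inv}. By Verdier duality, $\RG(Y,F^\vee\otimes E)=\Hom(F,E)$ is, up to a shift, the dual of $\RG_c(Y,F\otimes E^\vee)$. This vanishes too, because $F$ is null. But the cone of
\[
\RG_c(Y,F^\vee\otimes E)\longrightarrow\RG(Y,F^\vee\otimes E)
\]
is the cohomology of the ends of $Y$. It equals $\Hom(E|_N,E|_N)\neq0$, a contradiction.

\emph{Case (B).} Let $\bar X=X\cup\partial X$ be the visual compactification and fix $o\in X$. The set $K$ lies within bounded distance of $\Gamma o$. Since the support of $F$ is not compact, there are points $x_j$ in the support of $\tilde F$ with
\[
\mathrm{dist}(x_j,o)=\mathrm{dist}(x_j,\Gamma o)\to\infty.
\]
We may assume that $x_j\to\zeta\in\partial X$. The ray $\rho$ from $o$ to $\zeta$ then satisfies $\mathrm{dist}(\rho(\tau),\Gamma o)=\tau$. By quasi-convexity, every ray from $o$ to a limit point of $\Gamma o$ stays within bounded distance of $\Gamma o$. So $\zeta$ is not a limit point of $K$.

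Choose an open truncated cone neighbourhood $\Omega\subset\bar X$ of $\zeta$ which is disjoint from $K$. The set $U:=\Omega\cap X$ is contractible and contains $x_j$ for large $j$. Hence $\tilde F$ is locally constant and non-zero on $U$. In the same way we find a cone neighbourhood $\Omega'$ of a point of $\partial X$, disjoint from $K$, such that $\tilde H$ is locally constant and non-zero on $U':=\Omega'\cap X$.

The pairs of endpoints of axes are dense in $\partial X\times\partial X$, see \cite{Eb}. So there is $t\in\pi_1(Q)$ with attracting fixed point $t^+\in\Omega$ and repelling fixed point in $\Omega'$. As $m\to\infty$, the sets $t^m(\bar X\setminus\Omega')$ converge uniformly to $t^+$. For large $m$ we therefore have $X=U\cup t^mU'$, and Lemma \ref{wall} with $V=t^mU'$ gives \eqref{goal} for $g=t^m$. Moreover, $t^mK$ converges uniformly to $t^+$, which is not a limit point of $K$. Thus $\mathrm{dist}(K,t^mK)\to\infty$. This distance depends only on the class of $t^m$ and is zero for the trivial class. Hence we obtain infinitely many non-trivial classes.
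\end{proof}

\subsection{The chord conjecture}

\begin{proof}[Proof of Theorem \ref{chord}]
If $\alpha$ has no chord of trivial class, then $\Lambda$ is hypertight with $\alpha_0=\alpha$. By Theorem \ref{main}, $\alpha$ has chords in infinitely many classes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\Gamma$ be the image of $\pi_1(\Lambda)$. It is finitely generated. In all four situations $Q$ is aspherical of dimension at least two. Hence $\pi_1(Q)$ is torsion free, and its free subgroups have infinite index.

i) The group $\Gamma$ is trivial, so we are in case (A) with $N$ a point.

ii) Free subgroups of $\Gamma$ lift to $\pi_1(\Lambda)$, so $\Gamma$ has no non-abelian free subgroup. In a torsion free hyperbolic group such a subgroup is trivial or infinite cyclic, and hence quasi-convex. We are in case (B).

iii) It suffices to find a chord for a component of the preimage of $\Lambda$ over a finite cover of $Q$. In particular we may assume that $Q$ is orientable. By the tameness theorem \cite{Ag,CG} and the covering theorem \cite{Ca}, either $\Gamma$ is geometrically finite, or some finite cover $Q'$ of $Q$ fibres over the circle with fibre group $\pi_1(N)$ of finite index in $\Gamma$. In the first case $\Gamma$ is quasi-convex and we are in case (B). In the second case $\Gamma\cap\pi_1(Q')=\pi_1(N)$, since $\pi_1(Q')/\pi_1(N)$ is torsion free. Then case (A) with $d=1$ applies over $Q'$.

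iv) We may assume that $\Gamma$ is non-trivial. Choose a generating tuple of minimal length, which is at most $k$. By a theorem of Gromov, in the form proved by Kapovich and Weidmann \cite{KW}, there is a constant $c(k)$ with the following property. Either $\Gamma$ is free and its orbit map to $X$ is a quasi-isometric embedding, or the tuple is Nielsen equivalent to one containing an element which moves some point of $X$ by less than $c(k)$. By minimality such an element is non-trivial, so the second alternative is impossible for $r(k):=c(k)$. We are in case (B).
\end{proof}

\appendix

\section{Proof of Lemma \ref{finite}}\label{app}

Since $\hat\Lambda$ is analytic, $F$ is weakly constructible \cite[Theorem 8.4.2]{KS}. We have to show that all stalks have finite rank. As $Y$ is connected and one stalk vanishes, it suffices to show that having finite rank is a locally constant condition on $Y$.

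Let $x\in Y$. By \cite[Proposition 8.3.12, Lemma 8.4.7]{KS}, every sufficiently small open ball $O$ around $x$ in an analytic chart satisfies $\RG(O,F)\cong F_x$, and the conormals of $\partial O$ miss $\hat\Lambda$. Let $y\in O$, and choose a ball $O'$ around $y$ with the same properties and with closure in $O$.

Choose a smooth function $f$ without critical points on $\bar O\setminus O'$, equal to $0$ on $\partial O'$ and to $1$ on $\partial O$. After a small perturbation in the interior, the graph of $df$ meets the cone over $\hat\Lambda$ transversely, and so in finitely many points. By the microlocal Morse lemma and the invariance of microstalks \cite[Corollary 5.4.19, Proposition 7.5.3]{KS}, the fibre of
\[
F_x\cong\RG(O,F)\longrightarrow\RG(O',F)\cong F_y
\]
is an iterated extension of the microstalks of $F$ at these points. Each of them has rank one. Hence $F_x$ has finite rank if and only if $F_y$ does. \qed

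\end{document}
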